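\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\title[No lower Ricci bound in dimension four]{Ricci flow of non-collapsed, positively curved four manifolds has no uniform lower Ricci bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
M.~Simon proved that a non-collapsed three manifold whose Ricci curvature is bounded from below has a Ricci flow, for a definite time, whose Ricci curvature obeys a definite lower bound. We show that this is false in dimension four, even if the initial metric has positive \emph{sectional} curvature. There is a complete metric on $\R^4$ with $\sec>0$, bounded curvature and Euclidean volume growth whose Ricci flow cannot exist with $\Ric\ge0$ up to time one. There are metrics on $S^4$ with $\sec\ge1$ and $\vol\ge v_0>0$ whose flows satisfy no common bound $\Ric\ge -o(1)/t$ on a common time interval. There is also a single complete, non-collapsed four manifold with $\sec\ge-1$ from which no flow satisfying Simon's estimates starts.
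\end{abstract}

\maketitle

\section{Introduction and statement of results}

The Ricci flow
\[
\frac{\partial}{\partial t}g(t)=-2\Ric(g(t)),\qquad g(0)=g_0,
\]
of R.~Hamilton \cite{Ha82} can be used to smooth Gromov--Hausdorff limits, provided that it satisfies estimates which do not depend on an upper bound for the curvature of $g_0$. Suppose that $(M,g_0)$ is complete and that
\begin{itemize}
\item[(a)] $\Ric(g_0)\ge k$,
\item[(b)] $\vol B_1(x)\ge v_0>0$ for all $x\in M$,
\item[(c)] $\sup_M|\Rm(g_0)|<\infty$.
\end{itemize}
In dimension three, Simon \cite{Si} found $T,K>0$, depending only on $k$ and $v_0$, and a solution on $[0,T)$ with
\begin{itemize}
\item[(a$_t$)] $\Ric(g(t))\ge-K$,
\item[(b$_t$)] $\vol B_1(x,t)\ge v_0/2$,
\item[(c$_t$)] $|\Rm(g(t))|\le K/t$,
\item[(d$_t$)] $e^{K(t-s)}d_s\ge d_t\ge d_s-K(\sqrt t-\sqrt s)$ for $s\le t$.
\end{itemize}
He deduced that limits of such three manifolds are manifolds. The estimate (a$_t$) is equivalent to the first inequality of (d$_t$), which is what identifies the limit space with the manifold carrying the limit flow.

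In dimension four one has to assume more than (a) to obtain these estimates, because of the Eguchi--Hanson metric. The classical candidate is
\begin{itemize}
\item[(a$'$)] $\sec(g_0)\ge k$.
\end{itemize}
There is then no obstruction of that kind: by Perelman's stability theorem, limits of manifolds satisfying (a$'$) and (b) are manifolds. Sectional curvature bounds are known not to be preserved, but (a$_t$) asks for much less. We prove that even (a$_t$) fails.

We call a smooth solution $(M,g(t))_{t\in[0,T]}$ \emph{admissible} if each $g(t)$ is complete and the curvature is bounded on $M\times[s,T]$ for each $s>0$. This includes all solutions on closed manifolds, all complete solutions of bounded curvature, and all complete solutions satisfying (c$_t$).

\begin{theo}\label{open}
There are constants $v,c>0$ and a complete metric $g_0$ of bounded curvature on $\R^4$, with
\[
\sec(g_0)>0,\qquad \vol B_r(x)\ge vr^4\quad\text{for all }x\in\R^4,\ r>0,
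\]
such that no admissible solution on $[0,1]$ with initial value $g_0$ satisfies $\Ric(g(t))\ge-c$ for all $t\in[0,1]$.
\end{theo}

The curvature and volume conditions in this theorem are scale invariant, so shrinking $g_0$ already contradicts the four dimensional version of Simon's theorem. There are closed examples as well.

\begin{theo}\label{closed}
There are constants $v_0,c>0$, times $t_j\searrow0$, and metrics $g_j$ on $S^4$ with
\[
\sec(g_j)\ge1,\qquad \vol(S^4,g_j)\ge v_0,
\]
such that the following holds for each $j$. Either the Ricci flow of $g_j$ becomes singular no later than $t_j$, or at some time in $[t_j/4,t_j]$ its Ricci tensor has an eigenvalue smaller than $-c/t_j$.
\end{theo}

By the theorems of Myers and Bishop--Gromov, the $g_j$ satisfy (b) uniformly. Thus (a$'$), (b), (c) do not imply (a$_t$) on a definite time interval. They do not even imply $\Ric\ge-\ep(t)/t$ for some fixed function $\ep(t)$ tending to zero with $t$. A bound $\Ric\ge-C/t$ would follow trivially from (c$_t$), so no improvement on the trivial rate is possible.

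The loss of uniformity can be turned into non-existence.

\begin{theo}\label{single}
There is a complete smooth four manifold with $\sec\ge-1$, satisfying \textup{(b)}, such that no admissible solution starting from it, on any interval $[0,T]$ with $T>0$, has Ricci curvature bounded from below.
\end{theo}

\begin{rema}
Products of the manifolds in Theorem \ref{closed} with a flat torus give counterexamples with $\sec\ge0$ in every dimension $n\ge4$. So Simon's theorem holds under (a$'$) precisely in dimensions at most three.
\end{rema}

\begin{rema}
We do not decide which alternative occurs in Theorem \ref{closed}, although we expect the second. In particular, this paper does not settle whether (a$'$), (b), (c) imply a definite existence time in dimension four. It shows that a proof cannot proceed, as it does in dimension three, through a uniform lower Ricci bound.
\end{rema}

\section{Previous results}

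R.~Hochard \cite{Ho} and Simon--Topping \cite{ST} removed assumption (c) in dimension three. In higher dimensions, Bamler--Cabezas-Rivas--Wilking \cite{BCW} obtained Simon's estimates from a lower bound on the curvature operator, and from several weaker conditions, the weakest being a lower bound in the sense of PIC1. Y.~Lai \cite{La} localised their results. These conditions all come from cones which the flow preserves, and none follows from (a$'$) when $n\ge4$. Lower curvature bounds along the flow are hypotheses in the regularity and uniqueness theorems of \cite{DSS} and \cite{Fl}. P.~Topping \cite{To} showed that limits of flows can lose their initial data in the absence of (a$_t$).

The closest earlier negative results concern exact preservation of positivity. L.~Ni \cite{Ni} showed that $\sec\ge0$ is not preserved on certain vector bundles, whose metrics are quotient metrics of the kind introduced by J.~Cheeger \cite{Ch}. Bettiol--Krishnan \cite{BK} showed that $\sec>0$ is not preserved on $S^4$ and $\C P^2$. D.~Knopf \cite{Kn} and D.~M\'aximo \cite{Ma} showed that $\Ric\ge0$ is not preserved in dimension four. B\"ohm--Wilking \cite{BW} found homogeneous metrics with $\sec>0$ on a twelve dimensional flag manifold which evolve to mixed Ricci curvature.

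Such an example does not by itself contradict (a$_t$), which holds for a short time for any one metric of bounded curvature. One has to produce negative Ricci curvature at arbitrarily small scales without losing volume. The local model must then have Euclidean volume growth, and if $\sec\ge0$ this forces it to be diffeomorphic to $\R^n$. Bundles over a non-trivial soul and closed homogeneous spaces are therefore of no direct use.

\section{Methods and structure of this paper}

Consider a four manifold which is a bundle of two-spheres over a very large surface. On the time scale of the fibres, the Ricci flow leaves the base unchanged and evolves each fibre by two dimensional Ricci flow. If the fibre over $u$ initially has area $A(u)$, then at time $t$ it has area close to $V=A(u)-8\pi t$. Non-negative Ricci curvature forces $V''\le CV$ along a geodesic of the base, at points where $V'=0$, with $C$ depending only on the base. This is a form of J.~Lott's observation \cite{Lo} that Ricci bounds descend to weighted limits. Now $V''=A''$ does not change with time, while $V$ tends to zero. So Ricci curvature must become negative if $A$ has a non-degenerate local minimum along some geodesic.

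Such a minimum is compatible with $\sec\ge0$ if the bundle has a connection with curvature, as in Cheeger's twisted metrics on $S^2\times\R^2$ \cite{Ch}. This needs a base of dimension two, and so cannot happen in dimension three. However, Cheeger's manifold contains a closed minimal surface, which an open manifold of positive curvature cannot contain. We tilt the sizes of the fibres in one direction of the base and keep the minimum in the other direction. This allows us to fit the relevant fibres inside a positively curved \emph{ball} with strictly convex boundary, and a cone can be attached to such a ball.

The ball is constructed in Section \ref{ball}. Section \ref{fibres} identifies its fibres and their areas. In Section \ref{loss} we prove the main technical result, Theorem \ref{local}: any flow whose initial metric contains these fibres, and which exists long enough, develops negative Ricci curvature. Section \ref{appl} derives the three theorems above. The appendix contains a standard consequence of pseudolocality.

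\section{A positively curved ball with convex boundary}\label{ball}

Write points of $\C\times\R^3$ as $p=(w,z)$, and put $Jz=(-z_2,z_1,0)$. For $\al>0$ let $X$ be the skew-symmetric linear vector field
\[
X(w,z)=(i\al w,Jz).
\]
The group $\R$ acts freely, properly and isometrically on the Euclidean space $\C\times\R^3\times\R$ by $s\cdot(p,r)=(e^{sX}p,r+s)$. The map $(p,r)\mapsto e^{-rX}p$ identifies the quotient with $Q=\C\times\R^3$. The quotient metric $G$ has $\sec\ge0$ by O'Neill's formula. If $G_0$ is the Euclidean metric, then on covectors
\begin{equation}\label{co}
G^{-1}=G_0^{-1}+X\otimes X.
\end{equation}
We use the slow variable
\[
u=\al w=x+iy.
\]
The symbols $D$, $D^2$ denote Euclidean derivatives in $u$, and $|\cdot|$, $\langle\cdot,\cdot\rangle$ are Euclidean unless marked otherwise. Throughout the paper
\[
\Lambda=10^5,\qquad \de=10^{-7}.
\]

A tangent vector of $Q$ at $p$ has a horizontal lift $(w',z',r')$ at $(p,0)$. We write $\dot u$ and $\ddot u$ for the first two derivatives of $u$, at the initial point, along the $G$-geodesic with this initial vector.

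\begin{lemm}\label{geo}
The pair $(\dot u,z')$ determines the tangent vector. Along the geodesic, the second derivative of $|z|^2$ is $2|z'|^2$. If $|u|\le6\de$ and $|z|\le2$, then
\begin{equation}\label{acc}
|\ddot u|\le50\big(\de|\dot u|^2+\al|\dot u||z'|+\de\al^2|z'|^2\big).
\end{equation}
\end{lemm}

\begin{proof}
Horizontality means that $r'=-\langle X(p),p'\rangle$, where $p'=(w',z')$. The geodesic is the projection $s\mapsto e^{-sr'X}(p+sp')$ of a straight line. Its $z$-component has length $|z+sz'|$, which gives the second claim.

Put $\xi=\al w'$ and $\eta=\al r'=-\langle iu,\xi\rangle-\al\langle Jz,z'\rangle$. Along the geodesic the slow variable equals $e^{-i\eta s}(u+s\xi)$. Hence
\[
\xi=\dot u+i\eta u,\qquad \ddot u=-2i\eta\dot u+\eta^2u,\qquad
(1+|u|^2)\eta=-\langle iu,\dot u\rangle-\al\langle Jz,z'\rangle .
\]
So $(\dot u,z')$ determines $\eta$ and then $\xi$. Under the stated bounds, $|\eta|\le6\de|\dot u|+2\al|z'|$, and
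\[
|\ddot u|\le(12\de+432\de^3)|\dot u|^2+4\al|\dot u||z'|+48\de\al^2|z'|^2.\qedhere
\]
\end{proof}

Fix a smooth function $\chi$ with $\chi=0$ on $(-\infty,3]$, $\chi''\ge\chi'\ge0$ and $\chi(4)\ge2$. For example, let $\chi'(s)$ be $e^s$ times a suitable non-decreasing function vanishing for $s\le3$. Define
\begin{align*}
H(u)&=\chi\big(|u-2\de|/\de\big), & \Phi(u)&=-x+\sqrt\de\,|u|^2+H(u),\\
\Psi(w,z)&=|z|^2+\Phi(u), & f(u)&=x+\Lambda|u|^2,
\end{align*}
and
\[
\Sigma_\al=\{\Psi=1\}\subset Q,\qquad W_\al=\Sigma_\al\cap\{f\le\de\},\qquad U_\al=\Sigma_\al\cap\{|u|<\de/2\}.
\]
These sets carry the metric induced by $G$. The term $-x$ in $\Phi$ tilts the sizes of the spheres $u=\text{const}$, and the term $H$ closes them off.

\begin{lemm}\label{convex}
For all sufficiently small $\al$, the manifold $W_\al$ is diffeomorphic to the closed four-ball, has $\sec>0$, and has strictly convex boundary. The closure of $U_\al$ lies in its interior.
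\end{lemm}

\begin{proof}
Let $E=\{|u-2\de|\le4\de\}\subset\{|u|\le6\de\}$. The function $\Phi$ is strictly convex, $\Phi(0)=0$, and $\Phi\ge2-6\de>1$ on $\partial E$. Thus $\{\Phi\le1\}\subset E$, and $\Sigma_\al$ is a smooth compact hypersurface on which $u\in E$ and $|z|^2\le1+6\de$. In particular \eqref{acc} applies along $\Sigma_\al$.

\emph{Step 1: curvature.} On $E$ we have $D^2H\ge|DH|/(4\de)$. In the radial direction about $2\de$ this follows from $\chi''\ge\chi'$, and in the angular direction from $|u-2\de|\le4\de$. Therefore
\[
D^2\Phi\ge2\sqrt\de+\frac{|DH|}{4\de},\qquad |D\Phi|\le2+|DH|,
\]
and so $D^2\Phi\ge\sqrt\de+50\de|D\Phi|$. By Lemma \ref{geo}, the Hessian of $\Psi$, evaluated on our tangent vector, satisfies
\begin{align*}
\Hess_G\Psi&=2|z'|^2+D^2\Phi(\dot u,\dot u)+\langle D\Phi,\ddot u\rangle\\
&\ge2|z'|^2+\sqrt\de|\dot u|^2-C\big(\al|\dot u||z'|+\al^2|z'|^2\big),
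\end{align*}
with $C$ independent of $\al$. For small $\al$ this gives
\begin{equation}\label{hpsi}
\Hess_G\Psi\ge|z'|^2+\tfrac12\sqrt\de|\dot u|^2.
\end{equation}
So $\Sigma_\al$ is strictly convex in $(Q,G)$, and it has $\sec>0$ by the Gauss equation.

\emph{Step 2: $f$ is strictly convex on $W_\al$.} For vectors tangent to $\Sigma_\al$,
\begin{equation}\label{restr}
\Hess_{\Sigma_\al}f=\Hess_Gf+\mu\Hess_G\Psi,\qquad \mu=-\frac{G^{-1}(df,d\Psi)}{G^{-1}(d\Psi,d\Psi)}.
\end{equation}
We bound $\mu$ from below on $W_\al$. There $x\le\de$ and $|Df-1|=2\Lambda|u|\le0.12$, where $Df$ is regarded as a complex number. Hence
\[
\langle Df,D(-x+\sqrt\de|u|^2)\rangle\le-\tfrac12,\qquad
\langle Df,u-2\de\rangle\le-\de+48\Lambda\de^2\le-\tfrac\de2 .
\]
The second inequality implies $\langle Df,DH\rangle\le-|DH|/8$. Furthermore $|Xf|=\al|y|\le6\al\de$, and $|X\Psi|\le6\al\de|D\Phi|$ because $X|z|^2=0$. By \eqref{co},
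\[
G^{-1}(df,d\Psi)\le\al^2\Big(-\frac12-\frac{|DH|}8+36\de^2(2+|DH|)\Big)\le-\frac{\al^2}4.
\]
Also $G^{-1}(d\Psi,d\Psi)=4|z|^2+O(\al^2)\le5$ for small $\al$. Thus $\mu\ge\al^2/20$.

Since $|Df|\le2$, the inequality \eqref{acc} gives
\[
\Hess_Gf\ge2\Lambda|\dot u|^2-100\big(\de|\dot u|^2+\al|\dot u||z'|+\de\al^2|z'|^2\big).
\]
We have $100\al|\dot u||z'|\le\Lambda|\dot u|^2+\al^2|z'|^2/40$. Together with \eqref{hpsi} and \eqref{restr}, this shows that on $W_\al$
\[
\Hess_{\Sigma_\al}f\ge(\Lambda-100\de)|\dot u|^2+\al^2\big(\tfrac1{40}-100\de\big)|z'|^2,
\]
which is positive definite.

\emph{Step 3: topology.} The compact set $W_\al$ maps onto the convex set $\{\Phi\le1\}\cap\{f\le\de\}$ with connected fibres, so it is connected. If $|u|\le\de/2$ then $f<\de$, so the closure of $U_\al$ lies in the interior of $W_\al$.

By Step 2, every critical point of $f|_{\Sigma_\al}$ in $W_\al$ is a non-degenerate local minimum. A critical point with $f=\de$ would be an isolated point of $W_\al$, which is impossible. So $\de$ is a regular value, and $\partial W_\al$ is strictly convex. By Morse theory $W_\al$ is a disjoint union of closed balls, and by connectedness there is only one.
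\end{proof}

\section{The fibres and their areas}\label{fibres}

For $|u|<\de/2$ let $S_u=\{z\in\R^3:|z|^2=1-\Phi(u)\}$, and let $\sigma_u$ be its round metric. Define a metric $h_u$ on $S_u$ and a metric $\ga$ on the $u$-plane by
\[
h_u^{-1}=\sigma_u^{-1}+\frac{Jz\otimes Jz}{1+|u|^2},\qquad
\ga^{-1}=\partial_x\otimes\partial_x+\partial_y\otimes\partial_y+iu\otimes iu .
\]
In polar coordinates, $\ga=d\rho^2+\rho^2(1+\rho^2)^{-1}d\theta^2$. In particular, lines through the origin are geodesics of $\ga$, and $d_\ga(0,u)=|u|$.

\begin{lemm}\label{product}
Let $\al_j\to0$ and $q_j\in U_{\al_j}$, and suppose that $u(q_j)\to u_0$ with $|u_0|<\de/2$. Then $(U_{\al_j},q_j)$ subconverges in the smooth pointed sense to the Riemannian product
\[
(\C,\ga(u_0))\times(S_{u_0},h_{u_0}),
\]
where $\ga(u_0)$ is regarded as a constant metric. The convergence can be realised by embeddings under which $w-w(q_j)$ is exactly the projection to $\C$.
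\end{lemm}

\begin{proof}
Translate $w$ so that $w(q_j)$ becomes $0$. On compact sets the hypersurfaces converge smoothly to $\C\times S_{u_0}$, and we parametrise them by rescaling $z$ while keeping $w$ fixed. The vector fields $X$ converge smoothly to $X_\infty=e+Jz$, where $e=iu_0$ is a constant vector field on $\C$. Since $X_\infty$ is tangent to $\C\times S_{u_0}$, the inverse of the limit metric is
\[
\sum_{a=1}^2\partial_a\otimes\partial_a+\sigma_{u_0}^{-1}+X_\infty\otimes X_\infty ,
\]
where $\partial_1,\partial_2$ are the coordinate fields of the $w$-plane.

Let $\lambda(w)=\langle e,w\rangle/(1+|e|^2)$, and apply the diffeomorphism $(w,z)\mapsto(w,\exp(-\lambda(w)J)z)$. It preserves $w$ and $\sigma_{u_0}^{-1}$, and it sends
\[
\partial_a\mapsto\partial_a-\frac{e_a}{1+|e|^2}Jz,\qquad X_\infty\mapsto e+\frac1{1+|e|^2}Jz .
\]
The mixed terms cancel, and the inverse metric becomes $\ga(u_0)^{-1}+h_{u_0}^{-1}$.
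\end{proof}

Let $A(u)$ be the area of $(S_u,h_u)$.

\begin{lemm}\label{area}
We have $\frac14<\frac{A(0)}{8\pi}\le\frac12$. The function $y\mapsto A(iy)$ is smooth and even, and its second derivative at $0$ is at least $2$.
\end{lemm}

\begin{proof}
Put
\[
a(m,b)=m\int_{S^2}\big(1+mb|Jz|^2\big)^{-1/2},
\]
where the integral is over the unit sphere. Then $A(u)=a\big(1-\Phi(u),(1+|u|^2)^{-1}\big)$. Since $|Jz|\le1$, we get $2\sqrt2\pi\le A(0)\le4\pi$.

The function $H$ vanishes near $0$, so $A(iy)=a\big(1-\sqrt\de y^2,(1+y^2)^{-1}\big)$. At $(m,b)=(1,1)$,
\[
\partial_ma\le4\pi,\qquad -2\partial_ba=\int_{S^2}\frac{|Jz|^2}{(1+|Jz|^2)^{3/2}}\ge2^{-3/2}\,\frac{8\pi}3>2.9 .
\]
The second derivative in question is $-2\sqrt\de\,\partial_ma-2\partial_ba\ge2.9-8\pi\sqrt\de>2$.
\end{proof}

\section{Loss of the lower Ricci bound}\label{loss}

We use two known results.

First, the Ricci flow of a metric of area $A$ on the two-sphere exists on $[0,A/8\pi)$ and has area $A-8\pi t$ at time $t$ \cite{Ha88,Cho}.

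The second is the Brunn--Minkowski inequality; see \cite{CMS} and \cite[Proposition 2.1]{St}. Let $P_+,P_-$ be non-empty compact subsets of a complete four manifold with $\Ric\ge-\kappa$, $\kappa\ge0$, and suppose that their union has diameter at most $1$. Let $Z$ be the set of midpoints of minimising geodesics from $P_-$ to $P_+$. Then
\begin{equation}\label{BM}
\vol(Z)^{1/4}\ge\frac{\vartheta(\kappa)}2\big(\vol(P_-)^{1/4}+\vol(P_+)^{1/4}\big),
\end{equation}
where $\vartheta(\kappa)\to1$ as $\kappa\to0$.

\begin{theo}\label{local}
The following holds for every sufficiently small $\al>0$. Let $(M^4,g(t))_{t\in[0,1]}$ be an admissible solution such that $(M,g(0))$ contains an open set isometric to $U_\al$. Then at some time in $[\frac14,1]$ the Ricci tensor has an eigenvalue smaller than $-\al^3$.
\end{theo}

\begin{proof}
Otherwise there are $\al_j\to0$ and admissible solutions $(M_j,g_j(t))$, with $U_{\al_j}\subset(M_j,g_j(0))$, such that $\Ric(g_j(t))\ge-\al_j^3$ for $t\in[\frac14,1]$.

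Choose $s_j\in(0,\frac14)$ so small that $g_j(s_j)$ is $1/j$-close to $g_j(0)$ in $C^j$ on the compact set $U_{\al_j}\cap\{|u|\le\de/4\}$. Replace $g_j(t)$ by $g_j(t+s_j)$. The solutions now have bounded curvature on $[0,\frac34]$, and the Ricci bound holds on $[\frac14,\frac34]$. The conclusion of Lemma \ref{product} remains true for the new initial metrics when $|u_0|<\de/4$.

Fix $\tau\in(\frac14,A(0)/8\pi)$ and put
\[
V(u)=A(u)-8\pi\tau .
\]
Choose $0<r<\de/16$ such that $V>0$ on the disc $O=\{|u|\le4r\}$. From now on $u$ denotes the projection $U_{\al_j}\to\C$, which is a sphere bundle over its image.

\emph{Step 1: the geometry at time $\tau$.} Let $q_j\in u^{-1}(O)$ with $u(q_j)\to u_0$. The Ricci flow of the limit in Lemma \ref{product} is the product of the static flat plane and the flow of $h_{u_0}$. It exists on $[0,\tau]$, because $V(u_0)>0$. By Lemma \ref{conv}, the solutions $g_j(t)$ converge to this product on $[0,\tau]$, under the same embeddings. This holds, after passing to a subsequence, for every sequence $q_j\in u^{-1}(O)$.

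Set $\hat g_j=\al_j^2g_j(\tau)$. Since $u=\al_jw$, the following statements therefore hold uniformly over $O$ as $j\to\infty$.
\begin{itemize}
\item[(i)] For non-zero covectors $\omega$ on $O$, $\ |u^*\omega|_{\hat g_j}/|\omega|_\ga\to1$.
\item[(ii)] The $\hat g_j$-diameters of the fibres of $u$ tend to zero.
\item[(iii)] The $g_j(\tau)$-area of the fibre over $u_0$ tends to $V(u_0)$.
\end{itemize}
By (i), (iii) and the coarea formula, for every Borel set $B\subset O$,
\begin{equation}\label{volume}
\al_j^{-2}\vol_{\hat g_j}\big(u^{-1}(B)\big)\to\int_B\frac{V(u)}{\sqrt{1+|u|^2}}\,dx\,dy .
\end{equation}
Moreover, uniformly for $q,q'$ over the disc $\{|u|\le r\}$,
\begin{equation}\label{dist}
d_{\hat g_j}(q,q')-d_\ga(u(q),u(q'))\to0 .
\end{equation}
For the upper bound, lift a minimising $\ga$-geodesic, which stays in $O$, orthogonally to the fibres, and then use (i) and (ii). For the lower bound, apply (i) to a curve from $q$ to $q'$ which stays in $u^{-1}(O)$. A curve which leaves $u^{-1}(O)$ has length at least $3r-o(1)$ by (i), whereas $d_\ga(u(q),u(q'))\le2r$.

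\emph{Step 2: midpoints in the base.} Near $(0,0)$ the midpoint map $m(p,p')$ of $\ga$ is smooth, with linear part $(p+p')/2$. It is odd, since $u\mapsto-u$ is an isometry. Hence its two partial differentials equal $\frac12\mathrm{Id}+O(|p|^2+|p'|^2)$.

Let $0<\ep<\ell<r/8$ with $\ell$ small, and let $B_\pm$ be the closed Euclidean discs of radius $\ep$ about $\pm i\ell$. Since $m(i\ell,-i\ell)=0$, all $\ga$-midpoints of $B_-$ and $B_+$ lie in the disc
\[
B_0=\{|u|\le(1+C_1\ell^2)\ep\}.
\]
The constant $C_1$ depends only on $\ga$. In particular it is independent of $\tau$.

\emph{Step 3: the contradiction.} We have $\Ric(\hat g_j)\ge-\al_j$. Apply \eqref{BM} in $(M_j,\hat g_j)$ to $P_\pm=u^{-1}(B_\pm)$, and call the set of midpoints $Z_j$. By \eqref{dist}, every point of $Z_j$ is within distance $\ell+\ep+o(1)$ of $P_+$. By (i), it therefore lies over $\{|u|\le r\}$ for large $j$. By \eqref{dist} again, $u(Z_j)$ eventually lies in any given neighbourhood of $B_0$.

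Let $j\to\infty$, using \eqref{volume}. Then divide by $(\pi\ep^2)^{1/4}$ and let $\ep\to0$. Since $V(i\ell)=V(-i\ell)$, we obtain
\[
(1+C_1\ell^2)^2\,V(0)\ge\frac{V(i\ell)}{\sqrt{1+\ell^2}}
\]
for all small $\ell>0$. By Lemma \ref{area}, $V(i\ell)\ge V(0)+\ell^2+o(\ell^2)$. Comparing the terms of order $\ell^2$ gives
\[
1\le\big(2C_1+\tfrac12\big)\big(A(0)-8\pi\tau\big).
\]
This is false when $\tau$ is close enough to $A(0)/8\pi$.
\end{proof}

\section{Applications}\label{appl}

Fix $\al$ so small that Lemma \ref{convex} and Theorem \ref{local} apply. Write $W=W_\al$, $U=U_\al$ and $c=\al^3$, and let $g_W$ be the metric of $W$. By parabolic rescaling, Theorem \ref{local} gives the following for every $t_0>0$.
\begin{itemize}
\item[($*$)] If an admissible solution exists on $[0,t_0]$ and its initial metric contains $(U,t_0g_W)$, then at some time in $[t_0/4,t_0]$ its Ricci tensor has an eigenvalue smaller than $-c/t_0$.
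\end{itemize}

We use the gluing theorem of Reiser--Wraith \cite[Theorem A and Corollary B]{RW}. Suppose that two manifolds with $\sec>k$ have isometric compact boundaries, and that the sum of the two second fundamental forms is non-negative, with the convention that convex boundaries have positive second fundamental form. Then the glued manifold has a smooth metric with $\sec>k$ which equals the original metrics outside an arbitrarily small neighbourhood of the gluing hypersurface. We always take this neighbourhood to be disjoint from $U$.

Let $N=\partial W$, with induced metric $h$ and second fundamental form $\mathrm{II}$. By Lemma \ref{convex} and the Gauss equation, there is $\beta>0$ with
\[
\mathrm{II}\ge\beta h,\qquad\sec(h)>\beta^2 .
\]
Recall that every sectional curvature of $ds^2+\phi(s)^2h$ is a convex combination of $-\phi''/\phi$ and a number $(\sec_h-\phi'^2)/\phi^2$.

\begin{proof}[Proof of Theorem \ref{open}]
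Give $[0,\infty)\times N$ the warped metric with
\[
\phi(s)=1+\tfrac\beta2\,(s+1-e^{-s}).
\]
It has bounded, positive sectional curvature. Its boundary has metric $h$ and second fundamental form $-\beta h$. Glue it to $W$.

The result is a complete metric on $\R^4$ with bounded, positive sectional curvature. Since $\phi\ge\beta s/2$, it has Euclidean volume growth, and Bishop--Gromov gives $\vol B_r(x)\ge vr^4$ for all $x$ and $r$. Apply ($*$) with $t_0=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
Let $s_j\searrow0$ be small, and put $\lambda_j=\beta\sin s_j$. The metric $ds^2+\beta^2\sin^2(s)\,h$ on $[s_j,\pi-s_j]\times N$ has $\sec\ge1$. Each of its two boundary components has metric $\lambda_j^2h$ and principal curvatures $-\cot s_j\ge-\beta/\lambda_j$.

The ball $(W,\lambda_j^2g_W)$ has the same boundary metric, and its principal curvatures are at least $\beta/\lambda_j$. Since $\lambda_j$ is small, it has $\sec\ge1$. Glue a copy of it to each end, keeping $\sec>\frac12$. The resulting manifold is the double of $W$, which is $S^4$. Let $g_j$ be one half of the glued metric.

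Then $\sec(g_j)\ge1$. All the $(S^4,g_j)$ contain the same region $[\pi/3,2\pi/3]\times N$, so their volumes have a positive lower bound. Apply ($*$) with $t_0=t_j=\lambda_j^2/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{single}]
Choose two disjoint small balls in the region common to all the $(S^4,g_j)$. For each $j$, remove the second ball from the $j$-th sphere and the first ball from the $(j+1)$-st sphere. Join the resulting boundaries by a tube with a smooth metric which does not depend on $j$.

This infinite connected sum is complete, and its sectional curvature is bounded from below. By Myers' theorem, every point is within distance $\pi$ of a tube. So (b) holds for some $v_0>0$, by Bishop--Gromov.

Suppose that an admissible solution exists on $[0,T]$. Then ($*$) applies with $t_0=t_j$ for all large $j$, and so the Ricci curvature is not bounded from below. A constant rescaling arranges $\sec\ge-1$.
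\end{proof}

\appendix

\section{Local dependence on the initial metric}

We need Perelman's pseudolocality theorem \cite[Theorem 10.3]{Pe}, in the form proved by P.~Lu \cite{Lu}. Given $n$ and $v>0$, there is $\ep_0>0$ with the following property. Let $g(t)$, $t\in[0,(\ep_0r)^2]$, be a complete $n$-dimensional solution of bounded curvature. Suppose that at time zero $|\Rm|\le r^{-2}$ on $B_r(q)$ and $\vol B_r(q)\ge vr^n$. Then $|\Rm|(q,t)\le(\ep_0r)^{-2}$ for all $t\in[0,(\ep_0r)^2]$.

\begin{lemm}\label{conv}
Let $0<\tau<T$, and let $(M_j,g_j(t))_{t\in[0,T]}$ be complete solutions, each of bounded curvature. Let $(Y,k(t))_{t\in[0,\tau]}$ be a complete solution of the same dimension, with bounded curvature and injectivity radius bounded from below. Suppose that $\iota_j$ are embeddings into $M_j$ of open sets exhausting $Y$, and that $\iota_j^*g_j(0)\to k(0)$ smoothly on compact sets. Then $\iota_j^*g_j(t)\to k(t)$ smoothly on compact subsets of $Y\times[0,\tau]$.
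\end{lemm}

\begin{proof}
Choose $v$ and $r$ so that $|\Rm(k(t))|\le r^{-2}/2$ and all $r$-balls of $k(t)$ have volume at least $2vr^n$, for all $t\in[0,\tau]$. We may also assume that $\sigma=(\ep_0r)^2<T-\tau$.

Suppose that smooth convergence is known at a time $t_0\in[0,\tau)$. Let $\Omega\subset Y$ be compact. For large $j$, pseudolocality applies at time $t_0$ at every point of $\iota_j(\Omega)$. It gives $|\Rm(g_j)|\le\sigma^{-1}$ on $\iota_j(\Omega)\times[t_0,t_0+\sigma]$.

Shi's local estimates with controlled initial derivatives \cite[Theorem 14.16]{RF2} now bound all derivatives of the curvature on compact sets, up to time $t_0$ inclusive. So every subsequence of $\iota_j^*g_j(t)$ has a further subsequence converging smoothly to a Ricci flow on $Y\times[t_0,t_0+\sigma]$. This limit starts at $k(t_0)$ and has bounded curvature, so it is complete. Complete solutions of bounded curvature are determined by their initial values \cite{CZ}, so the limit equals $k(t)$ wherever both are defined.

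Hence the whole sequence converges on $[t_0,\min(\tau,t_0+\sigma)]$. Finitely many such steps reach $\tau$.
\end{proof}

\end{document}
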